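\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{lemma}{Lemma}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{thm}[lemma]{Theorem}

\DeclareFontEncoding{OT2}{}{}
\newcommand{\textcyr}[1]{{\fontencoding{OT2}\fontfamily{wncyr}\selectfont #1}}
\newcommand{\Sha}{{\mbox{\textcyr{Sh}}}}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathcal L}
\newcommand{\ks}{k^{\mathrm{sol}}}
\newcommand{\nr}{\mathrm{nr}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Alb}{\operatorname{Alb}}
\newcommand{\Sel}{\operatorname{Sel}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\rk}{\operatorname{rank}}

\title{Zero-cycles over solvable extensions of number fields}
\author{Claude}
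\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth projective variety over a number field. Assuming that
Shafarevich-Tate groups are finite, we show that $X$ has a zero-cycle of
degree one over a solvable extension if and only if its Albanese torsor has
a point over a solvable extension. In particular such a cycle exists on every
simply connected variety, and so on every smooth hypersurface of dimension at
least two, whatever its degree. The arithmetic input is that torsors under
certain abelian varieties with large Galois action are split by towers of
cyclic extensions.
\end{abstract}

\maketitle

\section{Introduction}
\noindent
Write $\ks$ for the maximal prosolvable extension of a number field $k$, and
call its finite subextensions the \emph{solvable extensions} of $k$. Our main
result describes the zero-cycles of degree one over $\ks$.

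\begin{thm}\label{main}
Let $X$ be a smooth, projective, geometrically integral variety over a number
field $k$, with Albanese torsor $X \to \Alb^1_X$. Assume that Jacobians of
curves over solvable extensions of $k$ have finite Shafarevich-Tate groups.
Then every point of $\Alb^1_X(\ks)$ is the sum of a zero-cycle of degree one
on $X$ over $\ks$. Thus $X$ has a zero-cycle of degree one over a solvable
extension if and only if $\Alb^1_X$ has a point over a solvable extension.
\end{thm}

\noindent
The torsor $\Alb^1_X$ has dimension $h^1(X,\mathcal O_X)$. When this number is
zero there is no condition left.

\begin{cor}\label{regular}
Under the same assumption, every such $X$ with $H^1(X,\mathcal O_X)=0$ has a
zero-cycle of degree one over a solvable extension of $k$. This holds in
particular for all smooth complete intersections of dimension at least two.
\end{cor}

\noindent
It is an old open problem whether every geometrically integral variety over
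$\Q^{\mathrm{sol}}$ has a rational point \cite[\S 11.5]{FJ}. Solvable points
are known to exist on curves of genus $0$, $2$, $3$ and $4$ \cite{Pal}, and on
smooth varieties whose dimension is large compared to their degree
\cite{Wooley}. \c{C}iperiani and Wiles \cite{CW} found them on the genus one
curves over $\Q$ which have points everywhere locally and semistable Jacobian;
see also \cite{Kim}. Theorem \ref{main} concerns the form of the problem in
which a point is replaced by a zero-cycle of degree one. It settles that form
for varieties with trivial Albanese variety, and reduces it to torsors under
abelian varieties in general. We stress that the theorem is conditional on the
finiteness of $\Sha$, and that it does not produce rational points on $X$.
Even under this hypothesis, the earlier constructions of zero-cycles on
varieties of general type that we know of are confined to curves and to special
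families, such as the surfaces $y^2=f_1(x_1)f_2(x_2)$ of \cite{CSS}. (Those
constructions do have the merit of working over $k$ itself.)

\medskip\noindent
Section 2 derives Theorem \ref{main} from a result on Weil-Ch\^atelet groups.
To state it, let $A$ be an abelian variety with a principal polarization
defined by a symmetric line bundle. The bundle determines a quadratic form $q$
on $A[2]$ refining the Weil pairing. Put
\[ G_2=\Omega(q)=\{\gamma\in O(q) : \rk(\gamma-1) \text{ is even}\}, \]
a subgroup of index two in $O(q)$, and put $G_p=\Sp(A[p])$ for odd primes $p$.

\begin{thm}\label{torsors}
Let $A$ be an abelian variety of dimension $g\geq 4$ over a number field $k$,
and let $p$ be a prime. Suppose that:
\begin{itemize}
\item[(a)] $A$ has a principal polarization defined by a symmetric line bundle
over $k$;
\item[(b)] at some finite place, $A$ has semistable reduction of toric rank one;
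\item[(c)] the image of Galois in $\Aut A[p]$ contains $G_p$.
\end{itemize}
If $\Sha(A/K)$ is finite for every solvable extension $K/k$, then every element
of $H^1(k,A)$ of $p$-power order is split by a solvable extension.
\end{thm}

\noindent
To split a class of order $p$, we look for a cyclic twist of $A$ whose Selmer
group is spanned by that class. The Cassels-Tate pairing then forces the class
to come from a point. This use of the pairing is due to Swinnerton-Dyer
\cite{SD}, and was carried over to quadratic twists of abelian varieties by
Harpaz and Skorobogatov \cite{HS}. The twists of odd order, the role of
dihedral extensions, and the technique of adjusting a Selmer group one prime at
a time come from Mazur and Rubin \cite{MR1,MR2}. Section 3 sets up these tools,
Section 4 proves Theorem \ref{torsors}, and Section 5 comments on what remains
open.

\section{Theorem \ref{torsors} implies Theorem \ref{main}}
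\noindent
Fix an embedding $\overline k\subset\C$. Since $\ks$ contains all roots of
unity, it has cohomological dimension at most one \cite[II.3.3]{Serre}. Hence
its absolute Galois group is projective, and its finite extensions have trivial
Brauer group. Over these fields every rational divisor class on a smooth
projective curve therefore contains a rational divisor.

\subsection{Varieties with finite fundamental group}

\begin{prop}\label{finitepi}
Under the finiteness assumption of Theorem \ref{main}, let $Y$ be a smooth,
projective, geometrically integral variety over $\ks$ with $\pi_1(Y(\C))$
finite. Then $Y$ has a zero-cycle of degree one.
\end{prop}

\begin{proof}
By projectivity, the map from the \'etale fundamental group of $Y$ to the
absolute Galois group of $\ks$ has a section. So the universal cover of
$Y_{\overline k}$ descends to a cover of $Y$, and we may assume that $Y(\C)$ is
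simply connected. If $\dim Y\leq 1$, then $Y$ is a point or a conic and has a
rational point. Otherwise Lefschetz's theorem allows us to replace $Y$ by a
smooth linear section of dimension two. This surface is defined over a solvable
extension of $k$, which we rename $k$.

Let $H$ be an ample divisor on $Y$, let $D=K_Y+2mH$ with $m$ large, and put
$n=D^2$. A smooth member $C$ of $|D|$ has genus at least $4$. By adjunction,
$(K_Y+mH)|_C$ is a theta characteristic. If $C$ is defined over $k$, its
Jacobian therefore has a symmetric theta divisor over $k$, and satisfies (a).

Next consider the monodromy group $\Gamma\subset\Sp(H_1(C,\Z))$ of the family of
smooth members of $|D|$ over $\C$. It is generated by the transvections in the
vanishing cycles, which form a single orbit up to sign. They span $H_1(C,\Z)$,
because $H_1(Y,\Z)=0$. For large $m$, the system $|D|$ has a member whose only
singularity is of type $E_6$, and it induces a versal deformation of this
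singularity. So there are six vanishing cycles with intersection diagram $E_6$.
For a unimodular alternating lattice, Janssen's theorem
(\cite{Janssen}; see \cite[Th\'eor\`eme 3]{Beauville}) says that under these
conditions $\Gamma$ is either the full symplectic group or the stabilizer of a
quadratic refinement of the intersection form modulo $2$. As $\Gamma$ preserves
the form $q$ of our theta characteristic, it is the stabilizer of $q$. Thus the
reduction of $\Gamma$ modulo any prime $p$ contains $G_p$.

The discriminant in $|D|$ is geometrically irreducible. Its general member has
one node, and is irreducible because the vanishing cycles are nonzero in
homology. By the Lang-Weil estimates, for all but finitely many places $w$ the
reduction of $|D|$ has a geometrically irreducible one-nodal member over the
residue field. Fix such a $w$ and such a member. The Jacobian of any smooth lift
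satisfies (b).

Hilbert's irreducibility theorem is compatible with approximation at finitely
many places \cite{Ekedahl}. So there is a smooth lift $C$ over $k$ whose
Jacobian $J$ also satisfies (c) for all $p \mid n$. The curve $C$ has a divisor
of degree $n$, so the class of $\Pic^1_C$ in $H^1(k,J)$ is killed by $n$. By
Theorem \ref{torsors}, each of its primary components vanishes over $\ks$. Hence
$C$ has a divisor class of degree one over $\ks$, and a divisor in this class is
the required cycle on $Y$.
\end{proof}

\subsection{The general case}
Fix $z\in\Alb^1_X(\ks)$ and work over $\ks$. Taking $z$ as origin, we regard the
Albanese torsor as an abelian variety $M$, with Albanese map $a:X\to M$. We need
a zero-cycle of degree one whose sum in $M$ is $0$. For a curve this is
immediate, since $\Alb^1_X=\Pic^1_X$. By Lefschetz's theorem we may otherwise
assume that $X$ is a surface.

Choose a Lefschetz pencil $(C_t)_{t\in\PP^1}$ of very ample curves on $X$,
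smooth over $U\subset\PP^1$. For $t\in U$ let $Z_t$ be the fiber over $0$ of the
map $\Pic^1_{C_t}\to M$. It is a torsor under
\[ P_t=\ker(\Pic^0_{C_t}\to M), \]
which is connected because $H_1(C_t,\Z)\to H_1(X,\Z)$ is onto. The $Z_t$ form a
smooth projective family $Z^{\circ}\to U$. Extend it to a morphism $Z\to\PP^1$
with $Z$ smooth and projective. We claim that $\pi_1(Z(\C))$ is finite.

We first check that, over $\C$, every fiber of $Z\to\PP^1$ has a component of
multiplicity one. Let $t_0\in\PP^1(\C)$. The curve $C_{t_0}$ is reduced,
connected and ample. No nonconstant morphism from $X$ contracts it, so its image
lies in no translate of a proper abelian subvariety of $M$. It follows that for
large $m$ the map
\[ (x_0,\dots,x_m,y_1,\dots,y_m)\longmapsto \sum a(x_i)-\sum a(y_j), \]
defined on tuples of smooth points of $C_{t_0}$, is smooth somewhere. Since the
sum of two dense open subsets of $M$ is all of $M$, after increasing $m$ it is
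smooth at a tuple mapping to $0$. The scheme of tuples with sum $0$ on a varying
curve $C_t$ is then smooth over $\PP^1$ at this tuple, so it has a section over
an \'etale neighborhood of $t_0$. The divisor $\sum x_i-\sum y_j$ gives a section
of $Z^\circ$ over the punctured neighborhood, which extends to $Z$ by
properness. It meets the fiber over $t_0$ in a smooth point.

For a morphism of smooth complex varieties with connected general fiber and a
smooth point in every fiber, the sequence of fundamental groups of general fiber,
total space and base is exact \cite[Lemma 1.5]{Nori}. So $\pi_1(Z(\C))$ is a
quotient of $H_1(P_t,\Z)$. In particular it is abelian, and hence it is a quotient
of the coinvariants of monodromy on $H_1(P_t,\Z)$. Now $H_1(P_t,\Q)$ is spanned
by the vanishing cycles, and the intersection form is nondegenerate on it because
$P_t$ is an abelian subvariety of the Jacobian. By the Picard-Lefschetz formula
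its coinvariants vanish. This proves the claim.

By Proposition \ref{finitepi}, $Z$ has a zero-cycle $\sum n_iz_i$ of degree one,
which we may move into $Z^\circ$. Let $E_i$ be the residue field of $z_i$. The
point $z_i$ is a divisor class of degree one, with sum $0$, on a member of the
pencil defined over $E_i$. Choose a divisor in this class and push it forward to
$X$. We get a zero-cycle $c_i$ over $\ks$ of degree $[E_i:\ks]$ and sum $0$. Then
$\sum n_ic_i$ has degree one and sum $0$, which proves Theorem \ref{main}.

\section{On the Selmer groups of cyclic twists}
\noindent
In this section $A$ is an abelian variety over a number field $K$ satisfying (a),
$p$ is a prime, and $W=A[p]$. We write $\mathfrak g_K$ for the absolute Galois
group. A place is \emph{good} if it is finite, prime to $2p$, and of good
reduction for $A$.

The Weil pairing and Tate duality give each $H^1(K_v,W)$ a nondegenerate
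symmetric bilinear form. A subspace is \emph{Lagrangian} if it equals its own
orthogonal complement. The Kummer image of $A(K_v)/pA(K_v)$ is Lagrangian
\cite[I.3]{Milne}. At a good place with Frobenius $\gamma$, this image is
\[ H^1_{\nr}(K_v,W)\cong W/(\gamma-1)W, \]
and $\dim H^1(K_v,W)=2\dim W(K_v)$.

\subsection{Local conditions}
Let $\chi:\mathfrak g_K\to\Z/p\Z$ be a nonzero character, cutting out the field
$L$. Let $R$ be the Weil restriction of $A$ from $L$ to $K$. Its geometric points
are the functions $f:\Z/p\Z\to A(\overline K)$, with Galois action
\[ (hf)(x)=h\big(f(x-\chi(h))\big). \]
Put $(\sigma f)(x)=f(x+1)$ and $\pi=\sigma-1$. Let $B=B_\chi\subset R$ be the
abelian subvariety defined by $\sum_x f(x)=0$. Then $\Z[\zeta_p]$ acts on $B$
through $\sigma$. The kernel $B[\pi]$ consists of the constant functions with
values in $A[p]$, so $B[\pi]=W$. For $p=2$, $B$ is the quadratic twist of $A$ and
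$\pi=-2$. Define
\[ \LL_v(\chi_v)=\ker\big(H^1(K_v,W)\to H^1(K_v,B)\big). \]
This is the Kummer image of $B(K_v)/\pi B(K_v)$. It depends only on the local
character $\chi_v$, and is defined for any local character. These subspaces cut
out the Selmer group $\Sel_\pi(B/K)\subset H^1(K,W)$, which maps onto
$\Sha(B/K)[\pi]$.

\begin{lemma}\label{local}
If $\chi_v=0$, or if $v$ is good and $\chi_v$ is unramified, then $\LL_v(\chi_v)$
is the Kummer image of $A(K_v)/pA(K_v)$. If $v$ is good and $\chi_v$ is ramified,
then $\LL_v(\chi_v)$ is a Lagrangian complement to $H^1_{\nr}(K_v,W)$, and
$\LL_v(-\chi_v)=\LL_v(\chi_v)$.
\end{lemma}

\begin{proof}
If $\chi_v=0$, then $B\cong A^{p-1}$ over $K_v$ with $W$ embedded diagonally, and
the assertion is clear. If $v$ is good and $\chi_v$ is unramified, then $B$ has
good reduction, so $\LL_v(\chi_v)=H^1_{\nr}(K_v,W)$.

Suppose that $v$ is good and $\chi_v$ is ramified. Inertia acts on $B[p^\infty]$
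through the group generated by $\sigma$, so $B(K_v^{\nr})[p^\infty]=W$. As
$v\nmid p$, it follows that $B(K_v)/\pi B(K_v)\cong W(K_v)$. If the Kummer class
of $Q\in W(K_v)$ is unramified, then $Q=\pi Q'$ with $Q'\in B(K_v^{\nr})$. This
forces $Q'\in W$ and $Q=0$. So $\LL_v(\chi_v)$ is a complement to the unramified
subspace.

For $p=2$ it is Lagrangian, being the usual Kummer image for a quadratic twist.
For odd $p$, the function $Q'(x)=xQ$ lies in $B$ and satisfies $\pi Q'=Q$. So the
Kummer class of $Q$ is $h\mapsto-\chi_v(h)Q$. Any two such classes are orthogonal,
since $\chi_v\cup\chi_v=0$. The last assertion also follows from this formula.
\end{proof}

\subsection{The Cassels-Tate pairing}
For an abelian variety $B$ with $\Sha(B/K)$ finite, the Cassels-Tate pairing
\[ \langle\ ,\ \rangle:\Sha(B/K)\times\Sha(B^\vee/K)\to\Q/\Z \]
is perfect and functorial. For each homomorphism $\psi:B\to B^\vee$ it satisfies
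\begin{equation}\label{flach}
\langle x,\psi y\rangle=-\langle y,\psi^\vee x\rangle,
\end{equation}
where biduality is normalized so that polarizations are symmetric. If $\psi$ is a
polarization defined by a line bundle over $K$, then $\langle x,\psi x\rangle=0$.
See \cite{Flach} and \cite{PS} for these facts. Condition (a) is inherited by
quadratic twists. So if $A'$ is $A$ or one of its quadratic twists and
$\Sha(A'/K)$ is finite, then
\begin{equation}\label{even}
\dim\Sha(A'/K)[\ell]\ \text{ is even for every prime }\ell.
\end{equation}

For twists of odd order there is no such constraint unless $L$ is dihedral over a
subfield. The next result is a variant of the one in the appendix of \cite{MR1}.

\begin{prop}\label{split}
Suppose that $\Sha(A/L)$ is finite and that $\Sel_\pi(B/K)$ is spanned by one
class $\eta$. If $p$ is odd, suppose also that $A$ and its polarization are
defined over a subfield $K_0$ with $[K:K_0]=2$, and that $L/K_0$ is dihedral.
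Then $\eta$ maps to zero in $H^1(L,A)$.
\end{prop}

\begin{proof}
The map $H^1(K,W)\to H^1(K,R)=H^1(L,A)$ factors through $H^1(K,B)$, and $\eta$
lands in $N=\Sha(B/K)[p^\infty]$. We show that $N=0$. It is finite, because $R$ is
isogenous to $A\times B$. Also $\dim N[\pi]\leq1$. For $p=2$ we conclude by
\eqref{even}.

Let $p$ be odd. Then $N$ is a cyclic module over the discrete valuation ring
$\Z_p[\zeta_p]$. The principal polarization of $R$ identifies $B^\vee$ with the
quotient $R/A$ by the constant functions, and its Rosati involution sends $\sigma$
to $\sigma^{-1}$. The endomorphism $\sigma-\sigma^{-1}$ of $R$ has kernel $A$ and
image $B$, so it induces an isomorphism $B^\vee\to B$. The inverse $\psi$ of this
isomorphism satisfies $\psi^\vee=-\psi$. By \eqref{flach}, the perfect pairing
\[ (x,y)=\langle x,\psi y\rangle \]
on $N$ is \emph{symmetric}. By functoriality it is invariant under $\sigma$.

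Let $L_0\subset L$ have degree $p$ over $K_0$. Weil restriction from $L_0$ to
$K_0$ gives models over $K_0$ of $R$, of its polarization, and of $B$. So the
generator $\tau$ of $\Gal(K/K_0)$ acts on the groups $\Sha$ of $B$ and $B^\vee$,
preserving the Cassels-Tate pairing. Since $L/K_0$ is dihedral,
$\tau\sigma\tau=\sigma^{-1}$. Hence $\tau\psi\tau=-\psi$ and
$(\tau x,\tau y)=-(x,y)$.

One of the two $\tau$-eigencomponents of a generator of $N$ is again a generator.
So we may choose a generator $x$ with $\tau x=\pm x$. For every integer $i$,
\[ (x,\sigma^ix)=-(\tau x,\tau\sigma^ix)=-(x,\sigma^{-i}x)
   =-(\sigma^ix,x)=-(x,\sigma^ix). \]
Thus $x$ is orthogonal to all of $N$, and $N=0$.
\end{proof}

\subsection{Making the rank odd}
For a quadratic extension $K'/K$, with corresponding twist $A'$, one has
\begin{equation}\label{kramer}
\dim\Sel_2(A/K)+\dim\Sel_2(A'/K)\equiv
\sum_v\dim A(K_v)/\mathrm{N}A(K'\otimes_K K_v)\pmod 2,
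\end{equation}
where $\mathrm N$ is the norm. This is due to Kramer \cite{Kramer} for elliptic
curves and to Morgan \cite{Morgan} for principally polarized abelian varieties.
The general case rests on the quadratic form on $H^1(K_v,A[2])$ defined by the
theta group \cite{PR}.

\begin{prop}\label{odd}
Suppose that Galois acts on $A[2]$ through $\Omega(q)$. Suppose also that at some
place $w$ the reduction of $A$ is semistable, with split toric part of rank one
and component group of even order. Then there is a quadratic extension $K'/K$ such
that, if $\Sha(A/K')$ is finite, $A(K')$ has odd rank.
\end{prop}

\begin{proof}
By weak approximation, choose $K'$ in which $w$ is inert and every other place
which is not good is split. We evaluate the sum in \eqref{kramer}. Split places
contribute $0$. At an inert place the norm is onto the points of the identity
component of the N\'eron model, by Lang's theorem and Hensel's lemma. So the good
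inert places contribute $0$, and $w$ contributes $\dim\Phi/2\Phi=1$, where $\Phi$
is its cyclic component group. At a ramified place, which is good, the norms are
$2A(K_v)$. Its contribution is $\dim A(K_v)[2]$, which is even because Frobenius
lies in $\Omega(q)$. So the sum is odd.

By \eqref{even} and the equality $A(K)[2]=A'(K)[2]$, the left side of
\eqref{kramer} is congruent to $\rk A(K)+\rk A'(K)=\rk A(K')$.
\end{proof}

\section{The proof of Theorem \ref{torsors}}
\noindent
We now assume the hypotheses of Theorem \ref{torsors} and keep the notation
$W=A[p]$. Put $r=1$ if $p$ is odd and $r=2$ if $p=2$. Since $g\geq4$, the group
$G_p$ has the following properties.
\begin{itemize}
\item It is perfect, and $W$ is an absolutely simple $G_p$-module.
\item $H^1(G_p,W)=0$.
\item It has an element $\gamma_0$ with no nonzero fixed vector, and an element
$\gamma_1$ whose fixed space has dimension $r$.
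\end{itemize}
The first is classical. The second holds for odd $p$ because $-1\in G_p$; for
$p=2$ see \cite{JP}. For the third with $p$ odd, take $\gamma_0=-1$, and let
$\gamma_1$ be a transvection on a nondegenerate plane and $-1$ on its orthogonal
complement. For $p=2$, note that a nondegenerate quadratic space of dimension
$2h\geq4$ has an isometry without nonzero fixed vectors. In the split case take a
Singer cycle of $GL_h(\F_2)$. In the nonsplit case take multiplication on
$\F_{4^h}$ by an element of order $2^h+1$. Apply this to $W$ to get $\gamma_0$,
and to the orthogonal complement of a nondegenerate plane to get $\gamma_1$.

\medskip\noindent
We will use two consequences of the Chebotarev density theorem. In both, $K$ is a
number field such that the image of $\mathfrak g_K$ in $\Aut W$ is exactly $G_p$.
Note that $K$ then contains the $p$th roots of unity.

\begin{lemma}\label{cheb}
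Let $V\subset H^1(K,W)$ be a finite-dimensional subspace, and let
$\varphi:V\to W/(\gamma_1-1)W$ be a linear map. There is a set of good places
$\lambda$ of positive density at which Frobenius acts on $W$ as $\gamma_1$, the
classes in $V$ are unramified, and the localization map
$V\to H^1_{\nr}(K_\lambda,W)$ is $\varphi$.
\end{lemma}

\begin{proof}
Choose cocycles representing a basis $\eta_1,\dots,\eta_m$ of $V$. On
$\mathfrak g_{K(W)}$ they define a homomorphism to $W^m$, whose image is a
$G_p$-submodule. If this submodule were proper, then by absolute simplicity some
nontrivial linear combination of the $\eta_i$ would vanish on $\mathfrak g_{K(W)}$.
That is impossible, since $H^1(G_p,W)=0$. So $\gamma_1$ has a lift to
$\mathfrak g_K$ on which the cocycles take any prescribed values. Apply
Chebotarev's theorem to this lift.
\end{proof}

\begin{lemma}\label{global}
Let $\Sigma$ be a finite set of places of $K$ containing all those which are not
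good, and let characters $\chi_v:\mathfrak g_{K_v}\to\Z/p\Z$ be given for
$v\in\Sigma$. There is a set of places $u\notin\Sigma$ of positive density for
which $H^1(K_u,W)=0$ and there exists a character
$\chi:\mathfrak g_K\to\Z/p\Z$ that restricts to each $\chi_v$, is ramified at $u$,
and is unramified outside $\Sigma\cup\{u\}$.
\end{lemma}

\begin{proof}
By Kummer theory, $\chi_v$ corresponds to an element $t_v\in K_v^*$ modulo $p$th
powers. Let $I$ be the id\`ele group of $K$, and let $E/K$ be the class field of
the finite group
\[ I\Big/K^*I^p\prod_{v\notin\Sigma}\mathcal O_v^*. \]
Since $G_p$ is perfect, $E$ is linearly disjoint from $K(W)$. So there is a set of
places $u$ of positive density with two properties. First, Frobenius acts on $W$
as $\gamma_0$, so that $H^1(K_u,W)=0$. Second, the id\`ele which is $t_v$ at
$v\in\Sigma$, a uniformizer at $u$, and $1$ elsewhere is trivial in the displayed
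group. This id\`ele then agrees with some $t\in K^*$ up to $p$th powers and units
outside $\Sigma$. Let $\chi$ be the Kummer character of $t$.
\end{proof}

\noindent
We turn to the theorem itself. Its hypotheses persist over every solvable
extension of $k$; for (c) this holds because $G_p$ is perfect. By induction on the
order, it suffices to split a class $\xi\in H^1(k,A)[p]$. Lift $\xi$ to
$\eta\in H^1(k,W)$.

\medskip\noindent
\textbf{Step 1: enlarging the base field.} We first move $\xi$ into $\Sha$ by an
extension with suitable completions. This device appears in \cite[\S2]{Clark},
where it is credited to Stein.

Given a place $v$ and a finite Galois extension $E_v/k_v$, there is a solvable
Galois extension of $k$ all of whose completions above $v$ contain $E_v$. Indeed,
$E_v/k_v$ is solvable, so after adjoining roots of unity it lies in a tower of
Kummer extensions. Approximate the successive radicands by global elements, and
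take the Galois closure.

Apply this at the finitely many places which are not good or where $\eta$ is
ramified, and then make a further abelian extension. We obtain a solvable extension
$K_0/k$ such that:
\begin{itemize}
\item $\eta$ is zero at each place of $K_0$ which is not good, and unramified at
the others;
\item Galois acts on $W$ with image $G_p$, and on $A[2]$ through $\Omega(q)$;
\item above the place in (b), the toric part is split and the ramification index
is even, so that the component group has even order.
\end{itemize}
Proposition \ref{odd} gives a quadratic extension $K/K_0$ with $A(K)$ of odd rank.
Let $\tau$ generate $\Gal(K/K_0)$. The image of $\mathfrak g_K$ in $\Aut W$ is
still $G_p$, so $A(K)[p]=0$. By \eqref{even}, the group $\Sel_p(A/K)$ has odd
dimension. It contains $\eta$, which is fixed by $\tau$. If $\eta$ is zero over
$K$ we are done, so assume that it is not.

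\medskip\noindent
\textbf{Step 2: shrinking the Selmer group.} Let $T$ be a finite set of good
places of $K$, each equipped with a ramified local character $\chi_v$ of order
$p$. Define $\Sel_T\subset H^1(K,W)$ by the conditions $\LL_v(\chi_v)$ at $v\in T$
and the Kummer conditions for $A$ elsewhere. All these conditions are Lagrangian.
For odd $p$ we require $T$ to be a union of pairs $\{\lambda,\tau\lambda\}$ of
distinct places, with $\chi_{\tau\lambda}=-\chi_\lambda^{\tau}$. Then $\tau$ acts
on $\Sel_T$, by Lemma \ref{local}.

We claim that $T$ can be chosen so that $\Sel_T=\F_p\,\eta$. Since
$\Sel_\emptyset=\Sel_p(A/K)$, it is enough to prove the following: if $\Sel_T$
contains $\eta$ and has odd dimension at least $3$, then $T$ can be enlarged so
that the dimension drops by $2$ and $\eta$ is retained. Each new place $\lambda$
will come from Lemma \ref{cheb}, applied to $V=\Sel_T$ and a map $\varphi$ with
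$\varphi(\eta)=0$. So $\eta$ is always retained. We may take $\lambda$ to be split
over $K_0$, since the other places have density zero. We give it any ramified
character of order $p$; one exists because $K$ contains the $p$th roots of unity.

Suppose that $p=2$. Choose $\varphi$ surjective, and let $T'=T\cup\{\lambda\}$. By
global reciprocity, the localization at $\lambda$ of a class in $\Sel_{T'}$ is
orthogonal to the localization of $\Sel_T$, which is all of
$H^1_{\nr}(K_\lambda,W)$. It is therefore unramified, and so it is zero by Lemma
\ref{local}. Hence $\Sel_{T'}=\ker\varphi$, which has codimension $2$.

Suppose that $p$ is odd, and let $T'=T\cup\{\lambda,\tau\lambda\}$. The space
$H^1(K_\lambda,W)$ is a hyperbolic plane. Its only isotropic lines are
$H^1_{\nr}(K_\lambda,W)$ and $\LL_\lambda(\chi_\lambda)$. Let $\widetilde{\Sel}$ be
the group obtained from $\Sel_T$ by dropping the conditions at $\lambda$ and
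$\tau\lambda$. By Poitou-Tate duality its image in
\[ H^1(K_\lambda,W)\oplus H^1(K_{\tau\lambda},W) \]
is Lagrangian. The two eigenspaces of $\tau$ on this sum are orthogonal. Each
projects isomorphically onto $H^1(K_\lambda,W)$, preserving the form up to a factor
of $2$. So for each sign, the image of the eigenspace $\widetilde{\Sel}{}^{\pm}$ in
$H^1(K_\lambda,W)$ is one of the two isotropic lines. It is the unramified line
exactly when $\varphi$ is nonzero on $\Sel_T^\pm$. Therefore
\[ \dim\Sel_{T'}^\pm=
\begin{cases}
\dim\Sel_T^\pm-1 & \text{if }\varphi(\Sel_T^\pm)\neq0,\\
\dim\Sel_T^\pm+1 & \text{if }\varphi(\Sel_T^\pm)=0.
\end{cases} \]
Let $(a,b)=(\dim\Sel_T^+,\dim\Sel_T^-)$. Then $a\geq1$, since $\eta\in\Sel_T^+$.
If $a\geq2$ and $b\geq1$, we can choose $\varphi$ nonzero on both eigenspaces and
pass to $(a-1,b-1)$, as required. If $b=0$, then $a\geq3$, and we first pass to
$(a-1,1)$. If $a=1$, then $b\geq2$, and we first pass to $(2,b-1)$. Both
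preliminary moves preserve $a+b$ and lead to the first case. The claim follows.

\medskip\noindent
\textbf{Step 3: constructing the extension.} Fix $T$ with $\Sel_T=\F_p\,\eta$, and
let $S$ be the set of places of $K$ which are not good.

For $p=2$, Lemma \ref{global} gives a character $\chi$ which is zero at the places
in $S$, equals $\chi_v$ at each $v\in T$, and is otherwise ramified exactly at one
place $u$, where $H^1(K_u,W)=0$.

For odd $p$, apply the lemma with the zero character on $S$ and with the characters
$(\chi_\lambda,0)$ at each pair $(\lambda,\tau\lambda)$ in $T$. Take $u$ split over
$K_0$, call the resulting character $\chi_0$, and put $\chi=\chi_0-\chi_0^\tau$.
Again $\chi$ is zero at the places in $S$ and equals $\chi_v$ at each $v\in T$. It
is otherwise ramified exactly at $u$ and $\tau u$, where the local groups $H^1$
vanish. As $\chi^\tau=-\chi$, the field cut out by $\chi$ is dihedral over $K_0$.

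In both cases Lemma \ref{local} gives
\[ \Sel_\pi(B_\chi/K)=\Sel_T=\F_p\,\eta. \]
The field $L$ cut out by $\chi$ is a solvable extension of $k$, so $\Sha(A/L)$ is
finite. By Proposition \ref{split}, $L$ splits $\xi$. This proves Theorem
\ref{torsors}.

\section{Concluding remarks}
\noindent
I. The finiteness of $\Sha$ enters twice. In Step 1 it transfers parity from the
$2$-Selmer group to the $p$-Selmer group. In Proposition \ref{split} it turns a
Selmer class into a rational point. The second use is the serious one. \c{C}iperiani
and Wiles obtain their points from the theory of Heegner points, and we know of no
substitute on a general Jacobian. For given $X$ and $z$, the hypothesis is needed
for only one Jacobian, over the solvable extensions of its field of definition.

\medskip\noindent
II. Theorem \ref{torsors} also applies directly to many curves. For smooth plane
curves of odd degree $d\geq5$, the monodromy group is the stabilizer of the natural
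theta characteristic \cite{Beauville}. Assume again that $\Sha$ is finite. Then,
outside a thin set, every such curve with geometrically irreducible one-nodal
reduction at some place has a divisor of degree one over a solvable extension.

\medskip\noindent
III. After Theorem \ref{main}, what is left of the problem for zero-cycles is
whether every torsor under an abelian variety over a number field has a solvable
point. Our method needs an extension over which the rank is odd, which is the only
purpose of (b). There are elliptic curves over number fields whose root number is
$+1$ over every finite extension \cite{DD}, so no such extension should exist for
them. Their torsors seem to require a different idea, and we do not know whether to
expect that they all have solvable points.

\medskip\noindent
IV. For a torsor under an abelian variety, a zero-cycle of degree one yields a
rational point. For other varieties it need not. In particular we do not prove,
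even conditionally, that every smooth surface in $\PP^3_{\Q}$ has a point over
$\Q^{\mathrm{sol}}$. Corollary \ref{regular} shows that, if $\Sha$ is finite, the
degrees of its closed points over $\Q^{\mathrm{sol}}$ have no common factor.

\end{document}
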